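\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\lf}{{\mathrm{lf}}}
\newcommand{\half}{{\tfrac{1}{2}}}

\begin{document}

\title{The dimension of the Fomin-Kirillov algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fomin-Kirillov algebra $\cE_n$ is a quadratic algebra
that was introduced as a model for Schubert calculus.
It is known to be finite dimensional for $n \le 5$.
We prove that it is infinite dimensional for every $n \ge 6$,
as are the two Nichols algebras of the transpositions in $S_n$.
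It follows that for $n \ge 6$ the group algebra is
the only finite dimensional complex pointed Hopf algebra with group $S_n$.
The proof uses the map from homology to relative homology
of a covering of a configuration space.
This map would vanish if $\cE_6$ were finite dimensional.
We show that it does not by constructing a holomorphic form
on a space of six-sheeted branched covers of the sphere.
\end{abstract}

\maketitle

\section{Introduction}

The algebra $\cE_n$ has one generator for each transposition
in the symmetric group $S_n$, and three families of quadratic relations.
Fomin and Kirillov \cite{FK99} introduced it
because it contains the cohomology ring of the flag manifold.
For $n = 3, 4, 5$ its dimension is $12$, $576$ and $8294400$.
Whether it is finite dimensional for any larger $n$
is a question that goes back to their paper.
The same question arose for the Nichols algebras of the transpositions
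in the work of Milinski and Schneider \cite{MS00}.
By \cite{AFGV11}, it is the only obstacle to classifying
the finite dimensional pointed Hopf algebras over $S_n$ for $n \ge 6$.
Partial results can be found in \cite{BLM16} and \cite{cB20},
but to our knowledge no $\cE_n$ has been shown to be infinite dimensional.
In Section~\ref{sec:main} we prove that $\cE_n$
and both Nichols algebras are infinite dimensional for all $n \ge 6$.

Our starting point is Bigelow's study \cite{sB02}
of the Lawrence-Krammer representation.
He works in a covering $\tilde{C}$ of the space of pairs of points
in a punctured disk,
and obtains a representation of the Temperley-Lieb algebra
as the image of the map $\iota$ from homology to relative homology.
He finds this image by cutting explicit cycles into triangles,
and by pairing with squares made from vertical edges.
For example, a square on two parallel edges is $1-t$ times a triangle.
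When a factor of this kind vanishes, so does a part of the image of $\iota$.

In Section~\ref{sec:cycles} we apply this method to configurations
of $m$ points labelled by transpositions in $S_6$.
The squares become cubes,
and the factor $1-t$ becomes the operator that defines the Nichols algebra.
If that algebra is finite dimensional then $\iota$ is zero for large $m$.
We then use the method in the opposite direction to \cite{sB02},
deducing that the factor is non-zero from the geometry of $\tilde{C}$.
The interior of $\tilde{C}$ is an algebraic variety,
so it is enough to find a square-integrable holomorphic $m$-form on it.
Section~\ref{sec:form} constructs one whenever $12$ divides $m$.
The construction rests on a numerical coincidence
for a nine dimensional representation of $S_6$.

We fix the following notation.
Vector spaces, algebras and homology groups are over $\C$
unless we say otherwise.
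The square $D \subset \C$ is the set of points
whose real and imaginary parts lie in $[-1,1]$.
We choose real numbers $-1 < p_1 < \dots < p_5 < 1$ and put
$$\phi(z) = (z-p_1)\cdots(z-p_5).$$
The Artin generators of the braid group $B_k$
are $\sigma_1,\dots,\sigma_{k-1}$.

\section{Definitions}

\subsection{The algebras}
\label{sec:algebras}

The {\em Fomin-Kirillov algebra} $\cE_n$ has generators
$x_{ij} = -x_{ji}$ for distinct $i,j \in \{1,\dots,n\}$, and relations
\begin{itemize}
\item $x_{ij}^2 = 0$,
\item $x_{ij}x_{kl} = x_{kl}x_{ij}$ for distinct $i,j,k,l$,
\item $x_{ij}x_{jk} + x_{jk}x_{ki} + x_{ki}x_{ij} = 0$ for distinct $i,j,k$.
\end{itemize}

Let $T_n$ be the set of transpositions in $S_n$,
and let $V_n$ be the vector space with basis $T_n$.
The group $B_k$ acts on $T_n^k$, and hence on $V_n^{\otimes k}$.
Here $\sigma_i$ changes only the entries in positions $i$ and $i+1$, by the rule
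$$(\tau,\tau') \mapsto (\tau\tau'\tau,\tau).$$
For $w \in S_k$, let $\sigma_w$ be the positive braid
given by a reduced word for $w$.
Put
$$\Omega_k = \sum_{w \in S_k} \mathrm{sgn}(w)\,\sigma_w
  \colon V_n^{\otimes k} \to V_n^{\otimes k}.$$
The {\em Nichols algebra} of the braiding
$\tau \otimes \tau' \mapsto -\tau\tau'\tau \otimes \tau$ is
$$\cB_n = \bigoplus_{k \ge 0} V_n^{\otimes k}/\ker \Omega_k.$$
Thus $\cB_n$ is finite dimensional
if and only if $\Omega_k = 0$ for all large $k$.
The subspace $V_6^{\otimes k}$ is invariant under $B_k$,
so $\cB_6$ embeds in $\cB_n$ for $n \ge 6$.

The span of the $x_{ij}$ has a braiding
$$x_{ij} \otimes x_{kl} \mapsto x_{\tau(k)\tau(l)} \otimes x_{ij},
  \qquad \tau = (i\,j).$$
Call its Nichols algebra $\cB'_n$.
We need two known facts.
The algebra $\cB'_n$ is a quotient of $\cE_n$, by \cite{MS00}.
The algebras $\cB_n$ and $\cB'_n$ have the same dimension in each degree,
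by a theorem of Vendramin \cite{lV12}.

From here until Section~\ref{sec:main} we take $n = 6$.

\subsection{A covering space}

Let $z = \{z_1,\dots,z_m\}$ be a set of $m$ points in $\C$.
Base the fundamental group of $\C \setminus z$
far out on the positive real axis.
A {\em labelling} of $z$ is a homomorphism
$$\rho \colon \pi_1(\C \setminus z) \to S_6$$
that sends a meridian of each $z_i$ to a transposition.
A standard system of meridians identifies the labellings with $T_6^m$.
Moving the points then gives the action of $B_m$ described above.

Let $C$ be the space of sets of $m$ distinct points in
$D \setminus \{p_1,\dots,p_5\}$.
Let $\tilde{C}$ be the space of triples $(z,\rho,y)$,
where $z \in C$, $\rho$ is a labelling of $z$, and $y$ is a complex number with
$$y^6 = \phi(z_1) \cdots \phi(z_m).$$
This is a finite, disconnected covering of $C$.
It is an oriented $2m$-manifold.
Its boundary consists of the triples for which some $z_i$ lies on $\partial D$.

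Define $\tilde{U}$ in the same way, with $\C$ in place of $D$.
Then $\tilde{U}$ is homeomorphic to the interior of $\tilde{C}$.
It is a finite covering of a smooth affine variety,so it is a smooth affine variety of dimension $m$
by the Riemann existence theorem.
Let $U$ be the variety obtained from $\tilde{U}$ by forgetting $y$.

\subsection{Two intersection pairings}
\label{sec:pairings}

Write $H^\lf_*$ for the homology of locally finite chains.
Such a chain may run off to where two points collide,
or where a point reaches a puncture.
This homology takes the place of the relative homology in \cite{sB02}.
Let
$$\iota \colon H_m(\tilde{C}) \to H^\lf_m(\tilde{C})$$
be the natural map.

Poincar\'e duality gives intersection pairings
\begin{align*}
\langle \cdot,\cdot \rangle &\colon
  H_m(\tilde{C}) \times H^\lf_m(\tilde{C},\partial\tilde{C}) \to \C, \\
\langle \cdot,\cdot \rangle' &\colon
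  H^\lf_m(\tilde{C}) \times H_m(\tilde{C},\partial\tilde{C}) \to \C.
\end{align*}
For $v \in H_m(\tilde{C})$ and $x \in H_m(\tilde{C},\partial\tilde{C})$
they satisfy
\begin{equation}
\label{eq:pairings}
\langle \iota v,x \rangle' = \langle v,x \rangle,
\end{equation}
where on the right $x$ is regarded as a locally finite class.
In particular, if $\iota = 0$
then any two classes in $H_m(\tilde{C})$ have intersection number zero.

\section{Some cycles}
\label{sec:cycles}

This section is devoted to the next theorem.

\begin{thm}
\label{thm:vanish}
Suppose $\Omega_k = 0$ for all $k > N$.
Then $\iota = 0$ whenever $m > 4N$.
\end{thm}

The relation between $\Omega_k$ and the homology of configuration spaces
is not new.
It goes back to Schechtman and Varchenko \cite{SV91},
and was developed for general Nichols algebras
by Kapranov and Schechtman \cite{KS20}.
For its use with labelled configurations, see \cite{ETW17}.
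We give a direct proof of the statement we need,
following the pattern of Sections 3 and 4 of \cite{sB02}.

\subsection{Cells}

Let $\Gamma$ be the union of the four open edges $(p_j,p_{j+1})$.
Let $\tilde{C}_l \subset \tilde{C}$ be the closed subset
where at most $l$ of the points lie outside $\Gamma$.
Each component of $\tilde{C}_0$ is a lift of a product of four open simplices,
of total dimension $m$.
Call such a component a {\em cell}.
Once oriented, a cell represents an element of $H^\lf_m(\tilde{C})$.

\begin{lem}
\label{lem:cells}
The cells span $H^\lf_m(\tilde{C})$.
\end{lem}

\begin{proof}
The space $D \setminus [p_1,p_5]$ is homeomorphic to $S^1 \times [0,\infty)$.
For $l \ge 1$, the space of configurations of $l$ points in it
is the product of a locally compact space with $[0,\infty)$.
The second coordinate is the least height of the $l$ points.
It follows that $\tilde{C}_l \setminus \tilde{C}_{l-1}$
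is also a product with $[0,\infty)$,
so its locally finite homology vanishes.
By the long exact sequence of a closed subset and induction on $l$,
the map $H^\lf_m(\tilde{C}_0) \to H^\lf_m(\tilde{C})$ is an isomorphism.
\end{proof}

\subsection{Cubes}

Take $m$ disjoint vertical edges
that run from the bottom of $D$ to the top and cross $\Gamma$.
The configurations with one point on each edge form a copy of $[-1,1]^m$ in $C$.
Call any lift of this to $\tilde{C}$ a {\em cube}.
Once oriented, a cube represents an element of
$H_m(\tilde{C},\partial\tilde{C})$.

A cube meets $\tilde{C}_0$ transversely in exactly one point,
and every cell is met by some cube.
So for each cell $e$ we can choose a cube $x_e$
that pairs to $1$ with $e$ and to $0$ with every other cell.

\begin{lem}
\label{lem:cubes}
Let $x$ be a cube, exactly $k$ of whose edges cross $(p_j,p_{j+1})$.
If $\Omega_k = 0$ then $x = 0$ in $H^\lf_m(\tilde{C},\partial\tilde{C})$.
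\end{lem}

\begin{proof}
Let $u_1 < \dots < u_k$ be the real parts of these $k$ edges.
Let $h_1,\dots,h_k$ be the heights of the points on them,
and let $h_{k+1},\dots,h_m$ be the heights of the other points.
For $0 \le s \le 1$, move the $i$th of the $k$ edges
so that its real part is $u_1 + s(u_i - u_1)$.
This gives a point of $C$ for each $(s,h) \in [0,1] \times [-1,1]^m$,
unless $s = 0$ and two of $h_1,\dots,h_k$ are equal.
Remove the exceptional set.
What is left is contractible, and it maps properly to $C$.
Lift this map to $\tilde{C}$ so that it agrees with $x$ at $s = 1$.
The lift is a locally finite homology, relative to $\partial\tilde{C}$,
from $x$ to the face $s = 0$.

The face $s = 0$ has $k!$ pieces, one for each order of $h_1,\dots,h_k$.
All of them are lifts of the same subset $\Delta$ of $C$,
which has $k$ points on one vertical edge and one point on each of $m-k$ others.
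Choose a standard system of meridians
in which those of the $k$ points are consecutive.
A lift of $\Delta$ is then specified by an element of $T_6^k$,
the labels of the other points, and the value of $y$.

We can pass from one piece to an adjacent one through the region $s > 0$.
In doing so we exchange two adjacent points by a half-twist
in a disk that contains no puncture and no other point.
This reverses the orientation induced on $\Delta$,
and does not affect $y$ or the labels of the other points.
Start from the piece $h_1 < \dots < h_k$ or the piece $h_1 > \dots > h_k$,
and go to any other piece by a shortest route.
Each pair of points is exchanged at most once,
and all the half-twists have the same sense.
The two starting pieces give opposite senses,
so we can choose the one for which the resulting braids are the $\sigma_w$.

Let $\tau \in T_6^k$ be the labels of the starting piece.
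Up to an overall sign, we have shown that
$$x = \sum_{w \in S_k} \mathrm{sgn}(w)\,[\Delta,\sigma_w \tau],$$
where $[\Delta,\tau']$ denotes the lift of $\Delta$ with labels $\tau'$.
This is the image of $\Omega_k \tau$
under the linear map $\tau' \mapsto [\Delta,\tau']$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
Let $v \in H_m(\tilde{C})$.
By Lemma~\ref{lem:cells}, $\iota v$ is a linear combination of cells.
By \eqref{eq:pairings}, the coefficient of $e$ is $\langle v,x_e \rangle$.
Since $m > 4N$, more than $N$ of the edges of $x_e$
cross one of the four edges of $\Gamma$.
Lemma~\ref{lem:cubes} now shows that $\langle v,x_e \rangle = 0$.
\end{proof}

\section{A holomorphic form}
\label{sec:form}

We now turn to the algebraic geometry of $\tilde{U}$.

\begin{thm}
\label{thm:form}
If $m$ is a positive multiple of $12$
then there is a non-zero holomorphic $m$-form $\omega$ on $\tilde{U}$ such that
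$$\int_{\tilde{U}} |\omega \wedge \bar{\omega}| < \infty.$$
\end{thm}

A labelling with trivial monodromy at infinity
determines a six-sheeted branched cover of $\PP^1$.
We will attach to it a vector bundle $\cW$ of rank nine.
The form $\omega$ will vanish where $\cW$
is not a sum of line bundles of equal degree.

This locus has been studied before.
Up to duality, $\cW$ is the bundle of quadrics of Casnati and Ekedahl \cite{CE96},
as is shown in \cite{CVZ23}.
Bujokas and Patel \cite{BP21} studied its splitting for a general cover,
and Deopurkar and Patel \cite{DP18} computed the class of the jumping locus
on a partial compactification of the space of covers.
We need estimates along the whole boundary,
so we will prove what we use.

\subsection{A representation of $S_6$}

The permutation representation of $S_6$
on the fifteen pairs in $\{1,\dots,6\}$
is the sum of $\C^6$ and a representation $W$ of dimension nine.
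This corresponds to the partition $(4,2)$.
If $g$ has $c_1$ fixed points and $c_2$ cycles of length two
then its trace on $W$ is
\begin{equation}
\label{eq:trace}
\binom{c_1}{2} + c_2 - c_1.
\end{equation}
Write the eigenvalues of $g$ on $W$ as $\exp(2\pi i e_j)$,
where $0 \le e_j < 1$, and put
$$a(g) = \sum_{j=1}^9 (e_j - \half)^2.$$
For a positive integer $k$, put
$$\epsilon_k = \half + \lfloor k/6 \rfloor - k/6,
  \qquad b(g,k) = a(g) - 9\epsilon_k^2.$$

\begin{lem}
\label{lem:numbers}
Suppose $g$ is a product of $k$ transpositions, and has order $r$.
\begin{itemize}
\item If $k = 1$ then $b(g,k) = \half$.
\item If $k = 2$ then $b(g,k) = 2/r$.
\item If $k \ge 2$ then $b(g,k) + k/2 - 1 > 0$.
\item If $k \ge 1$ then $b(g,k) + k/3 > 0$.
\end{itemize}
\end{lem}

\begin{proof}
The sequence $9\epsilon_k^2$ has period six,
and begins $1,\frac14,0,\frac14,1,\frac94$.
By \eqref{eq:trace}, we have the following table,
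in which $\zeta$ is a primitive cube root of unity.
$$
\begin{array}{c|c|l|c}
g & \text{trace} & \text{eigenvalues} & a(g) \\ \hline
(12)     & 3 & 1 \text{ six times},\ -1 \text{ three times}   & 3/2 \\
1        & 9 & 1 \text{ nine times}                           & 9/4 \\
(12)(34) & 1 & 1 \text{ five times},\ -1 \text{ four times}   & 5/4 \\
(123)    & 0 & 1,\zeta,\zeta^2 \text{ three times each}       & 11/12
\end{array}
$$
The first two claims follow.

For any $g$, the trace \eqref{eq:trace} is at least $-1$.
Also
$$1 + \cos 2\pi e = 2\sin^2 \pi(e-\half) \le 2\pi^2 (e-\half)^2.$$
Summing over the eigenvalues gives $a(g) \ge 4/\pi^2 > \frac14$.
Therefore $b(g,k) > 0$ for $k = 2,3,4$,
while $b(g,5) > -1$, and $b(g,k) > -2$ for all $k$.
Together with the first claim, these bounds give the last two.
\end{proof}

The second claim is the coincidence mentioned in the introduction.
It will make $\omega$ single-valued.
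The two inequalities will make $\omega$ square-integrable.

\subsection{A vector bundle}

Let $f \colon Y \to \PP^1$ be an $S_6$-cover with $m$ branch points,
each having a transposition as its monodromy.
Put
\begin{equation}
\label{eq:bundle}
\cW = (f_*\cO_Y \otimes W)^{S_6}.
\end{equation}
The actions of $S_6$ on points and on pairs give covers
$f_d \colon Y_d \to \PP^1$ of degree $d = 6$ and $d = 15$, and
\begin{equation}
\label{eq:split}
(f_{15})_*\cO = (f_6)_*\cO \oplus \cW.
\end{equation}
Over each branch point, $f_6$ has one simple ramification point
and $f_{15}$ has four.
The two direct images thus have degrees $-m/2$ and $-2m$,
and $\cW$ has degree $-3m/2$.

\begin{lem}
\label{lem:balanced}
If $m$ is a positive multiple of $12$ then there is a connected cover as above
with $\cW \cong \cO(-m/6)^9$.
\end{lem}

\begin{proof}
Suppose first that $m = 12$.
Let $Y_6$ be an elliptic curve, and let $A$ be a line bundle of degree six on it.
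A general pencil of sections of $A$ gives a map $f_6 \colon Y_6 \to \PP^1$
with twelve simple branch points.
Its monodromy group is transitive and is generated by transpositions,
so it is $S_6$.
Let $Y$ be the Galois closure.

A general point of $Y_{15}$ is a pair of points $\{\xi,\eta\}$ in a fibre of $f_6$.
Since $A = f_6^*\cO(1)$, any $u,u' \in H^0(A)$ give a global section
$$u(\xi)u'(\eta) + u(\eta)u'(\xi)$$
of $(f_{15})_*\cO \otimes \cO(2)$.
We claim that these sections span its general fibre.

Restrict $H^0(A)$ to a general fibre of $f_6$.
By Riemann-Roch, the six points impose five conditions on $H^0(A)$,
and any five of them impose independent conditions.
So the image is a hyperplane $\sum \gamma_j v_j = 0$ in $\C^6$,
and every $\gamma_j$ is non-zero.
The symmetric square of this hyperplane has dimension $15$.
It consists of symmetric matrices $(v_{ij})$
with $\sum_j \gamma_j v_{ij} = 0$ for all $i$.
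Such a matrix is determined by its $15$ entries above the diagonal.
Those entries therefore take arbitrary values, which proves the claim.

By \eqref{eq:split}, the general fibre of $\cW(2)$
is also spanned by global sections.
Choose nine that are generically independent.
Their determinant is a non-zero section of a line bundle of degree zero,
so it vanishes nowhere.
Hence $\cW \cong \cO(-2)^9$.

For general $m$, pull back $Y$ by a map $\PP^1 \to \PP^1$ of degree $m/12$
that is unramified over the twelve branch points.
Then $\cW$ pulls back to $\cO(-m/6)^9$.
The new cover is connected, because $f_*\cO_Y$ is the sum of $\cO$
and line bundles of negative degree, and so is its pullback.
\end{proof}

Fix $m$ and a cover as in the lemma.
After a M\"obius transformation,
its branch points avoid $p_1,\dots,p_5$ and $\infty$.
It then comes from a point of $U$.
Let $U_0$ be the component of $U$ containing that point.

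\subsection{A compactification}

We now count $\infty$ as a sixth puncture.
Let $M$ be the fibre of the forgetful map
$\overline{M}_{0,m+6} \to \overline{M}_{0,6}$ over $(p_1,\dots,p_5,\infty)$.
This is a smooth projective compactification
of the space of ordered configurations $(z_1,\dots,z_m)$.
Its boundary is a normal crossing divisor.
A general point of a boundary component corresponds to $\PP^1$
with one further sphere attached, which we call the {\em bubble}.
The components are of two kinds.
\begin{itemize}
\item In the {\em first kind}, the bubble carries $k \ge 2$ of the points $z_i$
      and no puncture.
\item In the {\em second kind}, it carries $k \ge 1$ of the points $z_i$
      and one puncture.
\end{itemize}

Consider the stack of admissible $S_6$-covers of the curves parametrised by $M$,
with monodromy a transposition at each $z_i$ and trivial at each puncture.
We use the following facts from \cite{ACV03}.
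This stack is a smooth proper Deligne-Mumford stack,
and is \'etale over the interior of $M$.
A chart at a boundary point is obtained from a chart of $M$
by replacing the smoothing parameter $t$ of each node by $s$, where $t = s^r$.
Here $r$ is the order of the monodromy $g$ around the node.
Over that node the cover has local equation $\xi\eta = s$,
and $g$ acts on $\xi$ and $\eta$
by mutually inverse primitive $r$th roots of unity.

Let $H$ be the union of the components of this stack
that contain our chosen cover, for some order of its branch points.
The group $S_m$ acts on $H$.
A point of $U_0$, together with an order of $z$, determines a point of $H$.

Each boundary component $E$ of $H$ has a kind, an integer $k$,
and a monodromy $g$ of order $r$.
The element $g$ is a product of $k$ transpositions,
and is defined up to conjugacy.
Put $\delta_E = rE$.
Then $\delta = \sum \delta_E$ is the pullback of the boundary of $M$.
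In any sum over $E$, the symbols $k$ and $g$ refer to $E$.

Let $\pi \colon X \to H$ be the family of genus zero curves pulled back from $M$.
Let $K$ be its relative canonical class,
and let $\Sigma \subset X$ be the sum of the $m$ sections $z_i$.
Let $\psi_i$ be the class of the cotangent line at $z_i$,
and put $\psi = \sum \psi_i$.
All divisor classes will have rational coefficients.
For classes $\alpha$ and $\beta$ on a family of curves over $H$,
we write $\alpha \cdot \beta$ for the pushforward of their product to $H$.

We use two standard formulas for a family $\pi'$ of nodal curves,
with relative canonical class $K'$ and boundary class $\delta'$.
See \cite[Chapter XIII]{ACG11}.
Put $\lambda(L') = c_1(R\pi'_* L')$ for a line bundle $L'$. Then
\begin{equation}
\label{eq:rr}
12\lambda(\cO) = K' \cdot K' + \delta', \qquad
\lambda(L') = \lambda(\cO) + \half L' \cdot (L' - K').
\end{equation}
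On $X$ we have $\lambda(\cO) = 0$.
With the adjunction formula, this gives
\begin{equation}
\label{eq:products}
K \cdot K = -\delta, \qquad
K \cdot \Sigma = \psi, \qquad
\Sigma \cdot \Sigma = -\psi.
\end{equation}

\subsection{A divisor}

\begin{lem}
\label{lem:divisor}
There is an effective $S_m$-invariant divisor $\Theta$ on $H$,
with integer coefficients, such that
$$2\Theta = \half\psi - \sum_E b(g,k)\,\delta_E
  \qquad \text{in } \mathrm{Pic}(H) \otimes \Q.$$
\end{lem}

\begin{proof}
We begin on the universal curve over $M$.
Contracting the bubbles maps this curve to $\PP^1$.
Over each boundary component of $M$, the bubbles sweep out a divisor $B$,
which has degree $-1$ on a general such bubble.
Let
$$L = \cO_{\PP^1}(m/6 - 1) \otimes
  \cO\Bigl(-\sum_B \lfloor k/6 \rfloor B\Bigr),$$
and pull this line bundle back to $X$.
It has degree $m/6-1$ on a fibre and degree $\lfloor k/6 \rfloor$ on a bubble.

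Formula \eqref{eq:bundle}, applied to the universal cover of $X$,
defines a coherent sheaf $\cW$ on $X$ that is flat over $H$.
On a fibre, $\cW \otimes L$ has Euler characteristic
$$-3m/2 + 9(m/6 - 1) + 9 = 0.$$
So $R\pi_*(\cW \otimes L)$ is locally represented by a square matrix.
The determinant of this matrix is a section of the inverse of
$\det R\pi_*(\cW \otimes L)$.
At our chosen cover we have $\cW \otimes L \cong \cO(-1)^9$,
which has no cohomology.
The section is therefore not identically zero on any component of $H$.
Let $\Theta$ be its divisor.
It is invariant under $S_m$, because $\cW$ and $L$ are.
By \eqref{eq:split},
$$-\Theta = \lambda(f_{15}^* L) - \lambda(f_6^* L).$$

We now apply \eqref{eq:rr} to the families $Y_d$.
Let $c$ be the number of ramification points over a branch point,
so $c = 1$ for $d = 6$ and $c = 4$ for $d = 15$.
These points sweep out a divisor $R$, and $K' = f_d^*K + R$.
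We have $f_d^*K \cdot R = c\psi$ and $R \cdot R = -c\psi/2$. Thus
$$K' \cdot K' = -d\delta + \tfrac32 c\psi.$$
Along $E$, each cycle of length $l$ of $g$ on the $d$ sheets
gives a node $\xi\eta = s^{r/l}$ of $Y_d$.
This contributes $\delta_E/l$ to $\delta'$. Therefore
$$\lambda(f_d^* L) = \frac{c}{8}\psi
  - \sum_E \sum_{\text{cycles}} \frac{l - 1/l}{12}\,\delta_E
  + \frac{d}{2} L \cdot (L-K) - \frac{c}{2} L \cdot \Sigma.$$

A cycle of length $l$ has eigenvalues $\exp(2\pi i e)$
for $e = 0,1/l,\dots,(l-1)/l$.
The sum of $\half e(1-e)$ over these is $(l - 1/l)/12$.
The same sum over the eigenvalues of $g$ on $W$ is $\frac98 - \half a(g)$.
Subtracting the case $d = 6$ from the case $d = 15$, we find
\begin{equation}
\label{eq:theta}
-\Theta = \tfrac38\psi - \tfrac98\delta + \half\sum_E a(g)\delta_E
  + \tfrac92 L \cdot (L-K) - \tfrac32 L \cdot \Sigma.
\end{equation}

To simplify this, put $P = L - K/2 - \Sigma/6$.
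By \eqref{eq:products},
$$\tfrac92 P \cdot P = \tfrac92 L \cdot (L-K) - \tfrac32 L \cdot \Sigma
  - \tfrac98\delta + \tfrac58\psi.$$
So \eqref{eq:theta} becomes
$$2\Theta = \half\psi - \sum_E a(g)\delta_E - 9 P \cdot P.$$

The class $P$ comes from the universal curve over $M$,
and we compute $P \cdot P$ there.
It has degree zero on a fibre.
Since $K$ has degree $-1$ on a bubble, $P$ has degree $\epsilon_k$ on a bubble.
Hence, away from a subset of codimension two in $M$,
it differs from $-\sum \epsilon_k B$ by a class pulled back from $M$.
Now $B \cdot B$ is minus the boundary component under $B$,
and distinct divisors $B$ meet only over a subset of codimension two.
Therefore $P \cdot P = -\sum_E \epsilon_k^2 \delta_E$ on $H$,
and the lemma follows.
\end{proof}

\subsection{Proof of the theorem}

For a boundary component $E$, put $\kappa_E = k$ if $E$ is of the first kind,
and $\kappa_E = 2k/3$ if it is of the second kind.

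Near a general point of a boundary component of $M$, with local equation $t$,
the points on the bubble have the form $z_i = z_0 + tw_i$.
Here $z_0$ is a variable for the first kind, and a puncture for the second kind.
If the puncture is $\infty$ then we have $z_i = 1/(tw_i)$ instead.
Consider the section $dz_i^{\otimes 3}/\phi(z_i)$
of the cube of the cotangent line at $z_i$.
If $z_i$ is on the bubble then this section vanishes to order $3$
for the first kind, and to order $2$ for the second kind.
This includes the case of $\infty$, since $\phi$ has degree five.
It has no other zeros or poles. Thus
$$\psi = \sum_E \kappa_E \delta_E.$$

By Lemma~\ref{lem:divisor}, the $\Q$-divisor
$$Z = 2\Theta + \sum_E \bigl(b(g,k) - \half\kappa_E\bigr)\delta_E$$
is zero in $\mathrm{Pic}(H) \otimes \Q$.
So for some positive integer $q$
there is a rational function $G$ on $H$ with divisor $qZ$.
Replace $G$ by the product of its translates under $S_m$, and $q$ by $m!\,q$.
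Then $G$ is invariant, and it defines a holomorphic function on $U_0$.
Its divisor there is the pullback of $2q\Theta$,
so locally it has a holomorphic $q$th root.
Put
$$\omega = G^{1/q} \prod_{i=1}^m \phi(z_i)^{-1/3}\,
  dz_1 \wedge \dots \wedge dz_m.$$
This is a non-zero multivalued holomorphic form on $U_0$,
whose branches differ by roots of unity.

Let us find its order along $E$.
In the coordinates above, the form
$\prod \phi(z_i)^{-1/3}\, dz_1 \wedge \dots \wedge dz_m$
is a unit times
$$t^{\kappa_E - 1}\,\frac{dt}{t} \wedge \mu
  \qquad\text{or}\qquad t^{\kappa_E}\,\frac{dt}{t} \wedge \mu,$$
for the first and second kinds respectively.
Here $\mu$ is the wedge of the differentials of the other local coordinates.
Let $j_E \ge 0$ be the multiplicity of $E$ in $\Theta$.
Since $t = s^r$, near a general point of $E$ we have
\begin{equation}
\label{eq:local}
\omega = u\,t^{\nu_E}\,\frac{dt}{t} \wedge \mu,
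\end{equation}
where $u$ is a nowhere zero holomorphic function on a chart of $H$, and
\begin{equation}
\label{eq:order}
\nu_E = \frac{2j_E}{r} + b(g,k) +
\begin{cases}
k/2 - 1 & \text{for the first kind,} \\
k/3     & \text{for the second kind.}
\end{cases}
\end{equation}

\begin{lem}
\label{lem:integrable}
The integral of $|\omega \wedge \bar{\omega}|$ over $U_0$ is finite.
\end{lem}

\begin{proof}
By \eqref{eq:order} and Lemma~\ref{lem:numbers}, every $\nu_E$ is positive.
Take a chart of $H$ in which the boundary is $s_1 \cdots s_l = 0$.
A suitable tensor power of $\omega$
is a meromorphic pluricanonical form on this chart.
It has no poles in the interior,
and its orders along the boundary are given by \eqref{eq:local}.
So $|\omega \wedge \bar{\omega}|$ is locally bounded by a constant times
$$|s_1|^{2r_1\nu_1 - 2} \cdots |s_l|^{2r_l\nu_l - 2}$$
times Lebesgue measure.
This is locally integrable, and $H$ is proper.
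\end{proof}

To control the monodromy of $\omega$ we use a theorem of
Wajnryb and Wi\'sniowska-Wajnryb \cite{WW12}; see also \cite{MP01}.
It states that the stabiliser in $B_m$ of any $m$-tuple of transpositions
is generated by the powers of half-twists that it contains.
Here a half-twist is any conjugate of $\sigma_1$.

\begin{lem}
\label{lem:monodromy}
The form $\theta = \omega \prod \phi(z_i)^{1/6}$ is single-valued on $U_0$.
\end{lem}

\begin{proof}
The monodromy of $\theta$ is a character $\chi$ of $\pi_1(U_0)$.
We will evaluate $\chi$ on loops along which $t$ turns through a fixed angle,
near a general point of some $E$, while the other coordinates stay fixed.
The value of $\chi$ does not change if we let $|t|$ tend to zero.
The unit $u$ in \eqref{eq:local} then tends to a constant along the loop.
So we can ignore $u$, and read off the monodromy from the power of $t$.

First let one point $z_i$ go around a puncture $p_j$.
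Then $t = z_i - p_j$, and $k = 1$ and $r = 2$.
By \eqref{eq:order} and Lemma~\ref{lem:numbers},
$\nu_E = j_E + \frac12 + \frac13$.
The exponent of $t$ in $\theta$ is greater by $\frac16$, so it is an integer.
Thus $\chi$ is trivial on these loops.
It therefore factors through the fundamental group
of the space obtained from $U_0$
by allowing the points to pass through $p_1,\dots,p_5$.
That group is the stabiliser in $B_m$ of an element of $T_6^m$.

Now consider the half-twist about an arc joining two of the points.
Let $\tau$ and $\tau'$ be the labels of these points, compared along the arc,
and let $r$ be the order of $g = \tau\tau'$.
The orbit of $(\tau,\tau')$ under $\sigma_1$ has exactly $r$ elements.
So the powers of the half-twist that lie in the stabiliser
are the powers of its $r$th power.
Shrink the arc, and call its endpoints $z_1$ and $z_2$.
The $r$th power of the half-twist turns $t = z_1 - z_2$ through an angle $r\pi$.
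It fixes the other coordinates, which are $z_1 + z_2$ and $z_3,\dots,z_m$.
The form $(dt/t) \wedge \mu$ does not depend on the order of $z_1$ and $z_2$.
By \eqref{eq:order} and Lemma~\ref{lem:numbers},
$$\nu_E = \frac{2(j_E + 1)}{r}.$$
The monodromy is thus $\exp(r\pi i\nu_E) = 1$.
By the theorem quoted above, $\chi$ is trivial.
\end{proof}

Choose a branch of $\theta$.
On the preimage of $U_0$ in $\tilde{U}$,
the form $\theta/y$ is single-valued and holomorphic,
and locally it is a root of unity times a branch of $\omega$.
Extend it by zero to the other components of $\tilde{U}$.
It is square-integrable by Lemma~\ref{lem:integrable}.
Theorem~\ref{thm:form} is now proved.

\section{The dimension of the algebra}
\label{sec:main}

Here is the main result.

\begin{thm}
\label{thm:main}
For every $n \ge 6$,
the algebras $\cE_n$, $\cB_n$ and $\cB'_n$ are infinite dimensional.
\end{thm}

Together with the known cases,
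this shows that $\cE_n$ is finite dimensional exactly when $n \le 5$.
The relations of $\cE_n$ have integer coefficients,
and the dimension of a graded piece cannot drop on reduction modulo a prime.
So for $n \ge 6$ it is infinite dimensional over every field.
We do not determine its rate of growth,
or whether the map from $\cE_n$ to $\cB'_n$ is an isomorphism.

\subsection{Proof of the theorem}

The link between Sections~\ref{sec:cycles} and~\ref{sec:form}
is a standard piece of Hodge theory.
Square-integrable forms play a similar part
in the work of Ramadas \cite{tR09} on conformal blocks.

\begin{lem}
\label{lem:hodge}
If $m$ is a positive multiple of $12$ then $\iota \neq 0$.
\end{lem}

\begin{proof}
Let $\omega$ be as in Theorem~\ref{thm:form}.
Choose a smooth projective compactification $\overline{U}$ of $\tilde{U}$,
with boundary a normal crossing divisor $J$.
A square-integrable holomorphic function extends across a hypersurface.
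So $\omega$ extends to a holomorphic $m$-form on $\overline{U}$,
and defines a class in the part $F^m H^m(\overline{U})$ of the Hodge filtration.
Restriction to $J$ respects this filtration,
and $F^m H^m(J) = 0$ because $J$ has dimension $m-1$ \cite{pD74}.
The class of $\omega$ therefore comes from some
$$\alpha \in H^m(\overline{U},J) = H^m_c(\tilde{U}).$$
We have
$$\int_{\tilde{U}} \alpha \cup \bar{\alpha}
  = \int_{\overline{U}} \omega \wedge \bar{\omega} \neq 0.$$
The Poincar\'e duals of $\alpha$ and $\bar{\alpha}$
are classes in $H_m(\tilde{U}) = H_m(\tilde{C})$
with non-zero intersection number.
By Section~\ref{sec:pairings}, $\iota \neq 0$.
\end{proof}

Suppose $\cB_6$ is finite dimensional.
Then there is an $N$ such that $\Omega_k = 0$ for all $k > N$.
Let $m$ be a multiple of $12$ that is greater than $4N$.
Theorem~\ref{thm:vanish} says that $\iota = 0$,
which contradicts Lemma~\ref{lem:hodge}.
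Hence $\cB_6$ is infinite dimensional.

Now let $n \ge 6$, and recall the facts in Section~\ref{sec:algebras}.
The algebra $\cB_n$ contains $\cB_6$,
the algebra $\cB'_n$ has the same dimension as $\cB_n$,
and $\cE_n$ maps onto $\cB'_n$.
All three are infinite dimensional, as Theorem~\ref{thm:main} asserts.

\subsection{Pointed Hopf algebras}

\begin{cor}
Let $n \ge 6$.
A finite dimensional complex pointed Hopf algebra
whose group of grouplike elements is $S_n$
is isomorphic to the group algebra of $S_n$.
\end{cor}

\begin{proof}
Any other such Hopf algebra gives a simple Yetter-Drinfeld module over $S_n$
whose Nichols algebra is finite dimensional; see \cite{AS02}.
Andruskiewitsch, Fantino, Gra\~na and Vendramin \cite{AFGV11}
proved that for $n \ge 6$ such a module must be one of the following.
\begin{itemize}
\item One of the two modules supported on the transpositions
      whose Nichols algebras are $\cB_n$ and $\cB'_n$.
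\item A module over $S_6$ supported on the class of $(12)(34)(56)$.
\end{itemize}
An outer automorphism of $S_6$ takes the class of $(12)(34)(56)$
to the transpositions, so the second case reduces to the first.
The first case is excluded by Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{AFGV11}

\bibitem[ACV03]{ACV03}
D.~Abramovich, A.~Corti and A.~Vistoli,
\emph{Twisted bundles and admissible covers},
Comm. Algebra \textbf{31} (2003), 3547--3618.

\bibitem[AFGV11]{AFGV11}
N.~Andruskiewitsch, F.~Fantino, M.~Gra\~na and L.~Vendramin,
\emph{Finite-dimensional pointed Hopf algebras with alternating groups are trivial},
Ann. Mat. Pura Appl. (4) \textbf{190} (2011), 225--245.

\bibitem[AS02]{AS02}
N.~Andruskiewitsch and H.-J. Schneider,
\emph{Pointed Hopf algebras},
New directions in Hopf algebras, MSRI Publ. \textbf{43} (2002), 1--68.

\bibitem[ACG11]{ACG11}
E.~Arbarello, M.~Cornalba and P.~Griffiths,
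\emph{Geometry of algebraic curves, Volume II},
Springer, 2011.

\bibitem[B\"ar20]{cB20}
C.~B\"arligea,
\emph{On the dimension of the Fomin-Kirillov algebra and related algebras},
preprint, 2020.

\bibitem[Big02]{sB02}
S.~Bigelow,
\emph{The Lawrence-Krammer representation},
arXiv preprint, April 2002;
Proc. Sympos. Pure Math. \textbf{71} (2003), 51--68.

\bibitem[BLM16]{BLM16}
J.~Blasiak, R.~I. Liu and K.~M\'esz\'aros,
\emph{Subalgebras of the Fomin-Kirillov algebra},
J. Algebraic Combin. \textbf{44} (2016), 785--829.

\bibitem[BP21]{BP21}
G.~Bujokas and A.~Patel,
\emph{Invariants of a general branched cover of $\PP^1$},
Int. Math. Res. Not. (2021).

\bibitem[CE96]{CE96}
G.~Casnati and T.~Ekedahl,
\emph{Covers of algebraic varieties I},
J. Algebraic Geom. \textbf{5} (1996), 439--460.

\bibitem[CVZ23]{CVZ23}
W.~Castryck, F.~Vermeulen and Y.~Zhao,
\emph{Scrollar invariants, syzygies and representations of the symmetric group},
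J. Reine Angew. Math. \textbf{796} (2023), 117--159.

\bibitem[Del74]{pD74}
P.~Deligne,
\emph{Th\'eorie de Hodge III},
Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[DP18]{DP18}
A.~Deopurkar and A.~Patel,
\emph{Syzygy divisors on Hurwitz spaces},
Contemp. Math. \textbf{703} (2018), 209--222.

\bibitem[ETW17]{ETW17}
J.~Ellenberg, T.~Tran and C.~Westerland,
\emph{Fox-Neuwirth-Fuks cells, quantum shuffle algebras,
and Malle's conjecture for function fields},
arXiv:1701.04541.

\bibitem[FK99]{FK99}
S.~Fomin and A.~N. Kirillov,
\emph{Quadratic algebras, Dunkl elements, and Schubert calculus},
Advances in geometry, Progr. Math. \textbf{172} (1999), 147--182.

\bibitem[KS20]{KS20}
M.~Kapranov and V.~Schechtman,
\emph{Shuffle algebras and perverse sheaves},
Pure Appl. Math. Q. \textbf{16} (2020), 573--657.

\bibitem[MS00]{MS00}
A.~Milinski and H.-J. Schneider,
\emph{Pointed indecomposable Hopf algebras over Coxeter groups},
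Contemp. Math. \textbf{267} (2000), 215--236.

\bibitem[MP01]{MP01}
M.~Mulazzani and R.~Piergallini,
\emph{Lifting braids},
Rend. Istit. Mat. Univ. Trieste \textbf{32} (2001), suppl.~1, 193--219.

\bibitem[Ram09]{tR09}
T.~R. Ramadas,
\emph{The ``Harder-Narasimhan trace'' and unitarity
of the KZ/Hitchin connection: genus 0},
Ann. of Math. (2) \textbf{169} (2009), 1--39.

\bibitem[SV91]{SV91}
V.~Schechtman and A.~Varchenko,
\emph{Quantum groups and homology of local systems},
Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991, 182--197.

\bibitem[Ven12]{lV12}
L.~Vendramin,
\emph{Nichols algebras associated to the transpositions
of the symmetric group are twist-equivalent},
Proc. Amer. Math. Soc. \textbf{140} (2012), 3715--3723.

\bibitem[WW12]{WW12}
B.~Wajnryb and A.~Wi\'sniowska-Wajnryb,
\emph{Lifting of homeomorphisms to branched coverings of the disk},
Trans. Amer. Math. Soc. \textbf{364} (2012).

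\end{thebibliography}

\end{document}
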